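\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\supp}{\operatorname{supp}}

\title{How Unstable Can a Capacitated Matching Game Be?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A capacitated matching game has a stable outcome exactly when its natural packing LP has an integral optimum. When it does not, the integrality gap measures the cost of restoring stability. If each deal takes one unit of capacity from each of two players, this gap is at most \(3/2\). We study two standard ways of making capacities more expressive.

In the first, nested groups of agents have capacities. The underlying problem is weighted integer multicommodity flow in trees. We prove that its integrality gap is at most \(2\). The previous bound was \(4\), and the factor \(2\) was known only for unit weights.

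In the second, a deal involves up to \(k\) players and takes an arbitrary amount of capacity from each. The underlying problem is \(k\)-column-sparse packing. We prove that its integrality gap is exactly \(2k-1\) for every \(k\geq3\), matching the known lower bound.

Both proofs give deterministic polynomial-time algorithms. We use them to stabilize the games and to compute approximate core allocations.
\end{abstract}

\section{Introduction}

\emph{Network Bargaining Games} (NBG)~\cite{KT} and \emph{Cooperative Matching Games} (CMG)~\cite{SS} model markets in which value is created by deals between players. In a NBG, one looks for a set of deals and a division of their values that leaves nobody with a better outside option. In a CMG, one looks for an allocation in the \emph{core}, that is, one that no coalition can improve on.

Let \(\nu\) be the maximum value of a feasible set of deals, and let \(\nu_f\) be the value of the natural LP relaxation. An instance is \emph{stable} if \(\nu=\nu_f\). When each player can make one deal, stability characterizes the existence of a solution for both games~\cite{DIN,KT}. This has motivated a line of work on how to \emph{stabilize} an instance by blocking players or deals~\cite{Bock,AHS,KS}.

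Bateni et al.~\cite{Bateni} gave the players capacities, and showed that stability still characterizes the NBG. Gerstbrein, Sanit\`a and Verberk~\cite{GSV} showed that in this setting a minimum set of players to block is hard to approximate, and that the core can be nonempty in an unstable instance. Sanit\`a and Verberk~\cite{SV} showed that a minimum stabilizing reduction of capacities can be found efficiently.

In all these models, instability has a bounded cost. The LP is half-integral, and so \(\nu_f\leq\frac32\nu\). This is the source of the factor \(2/3\) in the value kept by stabilizers~\cite{KS} and in approximate core allocations~\cite{Vazirani,XLF}. However, half-integrality relies on two restrictions: only individuals have capacities, and all deals have the same size. Dropping either restriction leads to a classical packing problem whose integrality gap has remained open. We ask:
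\emph{
\begin{itemize}
\item[(i)] How large can \(\nu_f/\nu\) be if nested groups, such as departments, firms and countries, limit the number of deals that cross their boundaries?
\item[(ii)] How large can \(\nu_f/\nu\) be if each deal involves up to \(k\) players and takes an arbitrary share of the capacity of each?
\end{itemize}
}

Question (i) concerns \emph{integer multicommodity flow in trees}. Garg, Vazirani and Yannakakis~\cite{GVY} proved a bound of \(2\) for unit weights. For arbitrary weights, Chekuri, Mydlarz and Shepherd~\cite{CMS} proved a bound of \(4\). Better bounds are known for half-integral solutions~\cite{CJR} and for large capacities~\cite{KPP}. To our knowledge, the general bound has not been improved.

Question (ii) concerns \emph{\(k\)-column-sparse packing integer programs}. After a bound of \(O(k^2)\)~\cite{PC}, Bansal, Korula, Nagarajan and Srinivasan~\cite{BKNS} gave an \((ek+o(k))\)-approximation and a lower bound of \(2k-1\) on the gap. The best approximation we know of is \(2k+o(k)\), due to Brubach et al.~\cite{BSSX}. These two algorithms use a strengthened LP. Parekh~\cite{Parekh} showed that the gap is \(3\) for \(k=2\), and at most \(2k\) if each deal takes the same amount from all its players. For unit demands and integer capacities the gap is at most \(k-1+1/k\)~\cite{FKS,CL,PP}, a bound recently extended to matroid constraints~\cite{CZ}.

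\paragraph{Our Results.}
In Section~\ref{sec:groups} we prove that the gap in (i) is at most \(2\), for all weights and capacities. This extends the guarantee of~\cite{GVY} to the weighted problem. As a consequence, such a game can be stabilized by lowering capacities while keeping half of \(\nu_f\). We do not determine the exact constant, which lies between \(3/2\) and \(2\).

In Section~\ref{sec:demands} we answer (ii) completely: the gap is exactly \(2k-1\) for every \(k\geq3\). Together with~\cite{Parekh}, this settles every \(k\geq2\). The upper bound holds for the natural LP, and hence for all its strengthenings.

Section~\ref{sec:core} turns both results into efficiently computable approximate core allocations. It also shows that with arbitrary demands the core is off by a factor of at most \(k\), even though bargaining can be off by \(2k-1\).

\section{Preliminaries and Notation}

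\paragraph{Problem definition.}
An instance consists of a set \(V\) of players with capacities \(c\in\R_{\geq0}^V\), and a set \(E\) of deals with weights \(w\in\R_{\geq0}^E\). All data are rational. A deal \(e\) involves a nonempty set of players, also denoted by \(e\), and takes an amount \(a_{ve}>0\) from each \(v\in e\). We set \(a_{ve}=0\) for \(v\notin e\). A set \(M\subseteq E\) is \emph{feasible} if \(\sum_{e\in M}a_{ve}\leq c_v\) for all \(v\). We let \(\nu\) be the maximum weight of a feasible set, and
\begin{equation}\label{eq:lp}
\nu_f:=\max\Big\{w^\top x:\ \sum_{e\in E}a_{ve}x_e\leq c_v\ \ \forall v\in V,\ \ 0\leq x\leq1\Big\}.
\end{equation}
A \emph{fractional solution} is a feasible point of \eqref{eq:lp}. We consider two classes of instances.

\smallskip\noindent
\textbf{Group capacities:} \(V\) is the edge set of a tree, the capacities are integers, each deal is the edge set of a path, and \(a_{ve}=1\) for \(v\in e\).

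\smallskip\noindent
\textbf{Arbitrary demands:} each deal involves at most \(k\) players and is feasible on its own, i.e., \(a_{ve}\leq c_v\).

\smallskip
To explain the first name, take a laminar family of groups of agents that contains all singletons, and represent each group by one player. The groups form the edges of a tree. A deal between two agents takes one unit from each group containing exactly one of them, and these groups form a path. If the tree is a star, we get the model of~\cite{GSV}.

\paragraph{Notation.}
We write \(t^+:=\max\{t,0\}\), \(w(M):=\sum_{e\in M}w_e\), and \(a_e^\top y:=\sum_{v\in e}a_{ve}y_v\). The support of \(x\) is \(\supp(x)\). Adding an element \(e\) to a set \(M\) is written \(M+e\).

\paragraph{Duality and stable outcomes.}
By LP duality,
\begin{equation}\label{eq:dual}
\nu_f=\min_{y\geq0}\Big\{c^\top y+\sum_{e\in E}(w_e-a_e^\top y)^+\Big\}.
\end{equation}
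An \emph{outcome} is a feasible set \(M\) together with prices \(y\in\R^V_{\geq0}\) per unit of capacity. It is \emph{stable} if players with unused capacity have price zero, \(w_e\geq a_e^\top y\) for \(e\in M\), and \(w_e\leq a_e^\top y\) for \(e\notin M\). The subsidy that compensates all violations of these conditions is
\[
\sum_{v\in V}y_v\Big(c_v-\sum_{e\in M}a_{ve}\Big)+\sum_{e\in M}(a_e^\top y-w_e)^++\sum_{e\notin M}(w_e-a_e^\top y)^+ .
\]
This equals the objective of \eqref{eq:dual} minus \(w(M)\). Hence the least possible subsidy is \(\nu_f-\nu\), and a stable outcome exists if and only if \(\nu=\nu_f\).

\section{Group Capacities}\label{sec:groups}

This section is devoted to the following result.

\begin{theorem}\label{thm:tree}
Let \(x\neq0\) be a fractional solution of an instance with group capacities, and let \(\theta\) be its smallest positive entry. One can compute in polynomial time a feasible set \(M\subseteq\supp(x)\) with
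\[
w(M)\geq\frac{w^\top x}{2-\theta}.
\]
In particular, \(\nu_f\leq2\nu\).
\end{theorem}

For half-integral \(x\) the factor is at most \(3/2\). This is tight for three unit-weight deals forming a triangle on the leaves of a unit-capacity star.

\paragraph{Overview of the strategy.}
We root the tree and cut each deal at its highest vertex into two \emph{legs}. If legs can be chosen independently, the problem becomes a circulation problem, and its LP is integral. We assign values to the legs from the bottom up. A leg gets the loss it would cause to the legs already considered, plus the entire net gain of its deal. The optimum of the leg problem is then twice the total gain. A top-down pass recovers a feasible set of deals and loses each gain at most once.

Giving each of two constraints its own threshold plus a common gain is an idea from the matroid intersection algorithm of Garg, Jordan and Svensson~\cite{GJS}. Here a deal meets an unbounded number of constraints, which do not form two matroids. What makes the idea work is that, in the bottom-up order, the legs not yet considered behave as substitutes.

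\paragraph{A more detailed description.}
Discard the deals outside \(\supp(x)\), so that each remaining deal is feasible on its own. Root the tree at any vertex. Extend each deal at both ends by new private pendant edges of capacity \(1\). This changes neither the feasible sets nor the fractional solutions. Direct all edges away from the root. Each deal now splits at its highest vertex into two nonempty directed paths, its legs. Legs of different deals are regarded as different objects. A set of legs is feasible if each edge \(v\) lies in at most \(c_v\) of them.

For each leg, add a \emph{return arc} of capacity \(1\) from its last vertex to its first. A tree carries no nonzero circulation, so a circulation in this network is determined by its values on the return arcs. Thus feasible sets of legs correspond bijectively to nonnegative integral circulations that respect the capacities.

Number the deals \(e_1,\dots,e_n\) so that the depths \(d_j\) of their highest vertices satisfy \(d_1\geq\dots\geq d_n\). Let \(B_j\) be the set of the two legs of \(e_j\), and let \(L_j:=B_1\cup\dots\cup B_j\). Once values \(p_\ell\) have been assigned to the legs in \(L_j\), define for \(X\subseteq L_n\setminus L_j\)
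\[
U_j(X):=\max\{p(Y):\ Y\subseteq L_j,\ X\cup Y\text{ is feasible}\},
\]
with \(U_j(X)=-\infty\) if \(X\) is infeasible. This value can be found by a minimum-cost circulation algorithm~\cite{Schrijver}. By definition,
\begin{equation}\label{eq:rec}
U_j(X)=\max_{Z\subseteq B_j}\big\{U_{j-1}(X\cup Z)+p(Z)\big\}.
\end{equation}

\begin{algorithm}[ht]
\caption{rounding with group capacities}\label{alg:tree}
\For{\(j=1,\dots,n\)}{
 \(t_\ell\leftarrow U_{j-1}(\emptyset)-U_{j-1}(\{\ell\})\) for both \(\ell\in B_j\)\;
 \(\delta_j\leftarrow\big(w_{e_j}-t(B_j)\big)^+\)\;
 \(p_\ell\leftarrow t_\ell+\delta_j\) for both \(\ell\in B_j\)\;
}
\(M\leftarrow\emptyset\), \(X\leftarrow\emptyset\)\;
\For{\(j=n,\dots,1\)}{
 \If{\(\delta_j>0\) and \(Z=B_j\) attains the maximum in \eqref{eq:rec}}{
  \(M\leftarrow M+e_j\), \(X\leftarrow X\cup B_j\)\;
 }
}
\Return \(M\)\;
\end{algorithm}

The next lemma says that the loss caused by a leg can only grow in the presence of later legs. Its first part rests on the classical fact that parallel arcs in a network are substitutes~\cite{GP}. We include the argument.

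\begin{lemma}\label{lem:sub}
For all \(j\), all \(X\subseteq L_n\setminus L_j\) and all \(Z\subseteq B_j\),
\[
U_{j-1}(X\cup Z)\leq U_{j-1}(X)-t(Z).
\]
Equality holds if \(X=\emptyset\).
\end{lemma}
\begin{proof}
Write \(U:=U_{j-1}\). For the inequality it suffices to show that
\begin{equation}\label{eq:sub}
U(X'+\ell)+U(\emptyset)\leq U(X')+U(\{\ell\})
\end{equation}
for every \(\ell\in B_j\) and every \(X'\subseteq L_n\setminus L_{j-1}\) with \(\ell\notin X'\), and to apply this once per leg of \(Z\). We may assume that \(X'+\ell\) is feasible.

Contract all vertices of depth at most \(d_j\) into a single vertex \(r\). The contracted edges are not used by any leg of \(L_j\), and \(X'\) respects their capacities, so they can be ignored. We also ignore the legs of \(X'\) that disappear. Every other leg of \(X'+\ell\) now starts at \(r\), so its return arc enters \(r\).

Let \(Y_1\) and \(Y_0\) attain \(U(X'+\ell)\) and \(U(\emptyset)\). Let \(f_1\) and \(f_0\) be the circulations of \((X'+\ell)\cup Y_1\) and \(Y_0\) in the contracted network. The integral circulation \(f_1-f_0\) has value \(1\) on the return arcs of \(X'+\ell\). By flow decomposition, there is a simple cycle through the return arc of \(\ell\) that traverses an arc forwards only if \(f_1>f_0\) on it, and backwards only if \(f_1<f_0\). Let \(g\) be its signed incidence vector. Both \(f_0+g\) and \(f_1-g\) lie coordinatewise between \(f_0\) and \(f_1\), and so they describe feasible sets of legs.

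The cycle enters \(r\) only once, and it does so along the return arc of \(\ell\). A return arc of \(X'\) could only be traversed forwards, into \(r\), so the cycle contains none of them. Hence \(f_0+g\) describes a set \(Y_0'+\ell\) and \(f_1-g\) describes a set \(X'\cup Y_1'\), with \(Y_0',Y_1'\subseteq L_{j-1}\). The two circulations sum to \(f_0+f_1\), so \(p(Y_0')+p(Y_1')=p(Y_0)+p(Y_1)\). This proves \eqref{eq:sub}.

For the equality, call an edge leaving \(r\), together with the subtree below it, a \emph{branch}. Each leg of \(L_j\) lies in a single branch, so the problem defining \(U(Z)\) splits into independent problems on the branches. The two legs of \(e_j\) lie in different branches, and therefore their losses add up.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We analyze Algorithm~\ref{alg:tree}. Let \(\Delta:=\sum_j\delta_j\). Since \(p(Z)=t(Z)+|Z|\delta_j\), Lemma~\ref{lem:sub} gives
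\begin{equation}\label{eq:step}
U_{j-1}(X\cup Z)+p(Z)\leq U_{j-1}(X)+|Z|\,\delta_j,
\end{equation}
with equality for \(X=\emptyset\). By \eqref{eq:rec}, \(U_j(\emptyset)=U_{j-1}(\emptyset)+2\delta_j\), and so \(U_n(\emptyset)=2\Delta\).

We first bound \(w^\top x\). Sending \(x_{e_j}\) units around each leg of \(e_j\), for all \(j\), gives a fractional circulation that respects the capacities. The capacities are integers, so its value is at most \(U_n(\emptyset)\). Moreover \(p(B_j)=t(B_j)+2\delta_j\geq w_{e_j}+\delta_j\). Therefore
\[
w^\top x\leq\sum_jx_{e_j}\big(p(B_j)-\delta_j\big)\leq2\Delta-\sum_jx_{e_j}\delta_j\leq(2-\theta)\Delta.
\]

We now show that \(M\) is feasible and \(w(M)\geq\Delta\). Consider the quantity \(w(M)+U_j(X)\) before iteration \(j\) of the second loop. Initially it equals \(2\Delta\). We claim that iteration \(j\) decreases it by at most \(\delta_j\).

If \(e_j\) is added, then \(\delta_j>0\), so \(p(B_j)=w_{e_j}+\delta_j\). Thus \(U_j(X)=U_{j-1}(X\cup B_j)+w_{e_j}+\delta_j\), as required. If \(e_j\) is not added, then either \(\delta_j=0\) or the maximum in \eqref{eq:rec} is attained with \(|Z|\leq1\). In both cases \eqref{eq:step} gives \(U_j(X)\leq U_{j-1}(X)+\delta_j\).

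At the end we have \(w(M)+U_0(X)\geq\Delta\). In particular \(U_0(X)\) is finite, so \(M\) is feasible, \(U_0(X)=0\), and \(w(M)\geq\Delta\).

The algorithm solves \(O(n)\) circulation problems. After scaling \(w\) to be integral, all values \(t_\ell\), \(\delta_j\) and \(p_\ell\) are integers between \(0\) and \(3w(E)\). Hence the running time is polynomial.
\end{proof}

The theorem yields a stabilizer that keeps half of the fractional value.

\begin{corollary}
Given an instance with group capacities, one can compute in polynomial time integer capacities \(c'\leq c\), and an outcome \((M,y)\) that is stable for \(c'\), such that \(w(M)\geq\nu_f/2\). Here \(\nu_f\) refers to the original instance.
\end{corollary}
\begin{proof}
Let \(x\) and \(y\) be optimal for \eqref{eq:lp} and \eqref{eq:dual}. Put the deals with \(x_e=1\) into \(M\), and subtract what they use from the capacities. Apply Theorem~\ref{thm:tree} to the remaining part of \(x\), if it is nonzero, and add the result to \(M\). Then \(M\) is feasible and \(w(M)\geq\nu_f/2\). Let \(c'_v\) be the amount that \(M\) takes from \(v\), so no capacity is unused. Deals in \(M\) have \(x_e>0\), and deals outside \(M\) have \(x_e<1\). By complementary slackness, the former satisfy \(w_e\geq a_e^\top y\) and the latter satisfy \(w_e\leq a_e^\top y\).
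\end{proof}

We remark that~\cite{CMS} also treats deals that take a common demand along their whole path, with no demand exceeding the smallest capacity. The gap of that problem is shown there to be at most \(11.542\) times the gap for unit demands. Theorem~\ref{thm:tree} thus lowers their bound of \(48\) to \(23.1\).

\section{Arbitrary Demands}\label{sec:demands}

We now determine the gap for the second class of instances.

\begin{theorem}\label{thm:sparse}
Let \(k\geq3\). Given an instance with arbitrary demands, one can compute in polynomial time a feasible set \(M\) with \(w(M)\geq\nu_f/(2k-1)\). No constant smaller than \(2k-1\) bounds \(\nu_f/\nu\) on all such instances.
\end{theorem}

\paragraph{Overview of the strategy.}
We use the fractional local ratio method of Bar-Yehuda et al.~\cite{BHNSS}. It needs one deal that is obstructed by little fractional mass, and such a deal is found by averaging. We measure obstruction by a coefficient that also accounts for many small deals jointly blocking a large one.

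Plain averaging loses an additive constant, for two different reasons. A player can be shared by one nearly full-size deal and many tiny ones, or by many deals of size about \(1/2\). We handle the first situation with a quadratic inequality (Lemma~\ref{lem:pair}). We handle the second by counting the tight constraints of an extreme point, as is done for hypergraph matchings in~\cite{FKS,CL}. Lemma~\ref{lem:scalar} shows that the two savings together cover every mixture of sizes.

\paragraph{A more detailed description.}
Scale the capacities to \(1\), so that \(a_{ve}\in(0,1]\) for \(v\in e\). Define
\[
q(a):=\frac{a}{1-a},\qquad \beta(a,b):=\min\Big\{1,\frac{b}{1-a}\Big\},
\]
with \(q(1):=\infty\) and \(\beta(1,b):=1\). Note that \(\beta(a,a)=\min\{1,q(a)\}\). For a deal \(e\), define \(b^e\in\R_{\geq0}^E\) by
\[
b^e_e:=1,\qquad b^e_f:=\sum_{v\in e\cap f}\beta(a_{ve},a_{vf})\quad\text{for }f\neq e.
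\]
Suppose that \(M\) is feasible and \(M+e\) is not. Then the deals of \(M\) take more than \(1-a_{ve}\) from some \(v\in e\), and hence
\begin{equation}\label{eq:block}
b^e(M)\geq1.
\end{equation}
For a fractional solution \(x\), let \(\cost(e):=\sum_fb^e_fx_f\). Our aim is to find a deal of cost at most \(2k-1\). We start with an inequality for a single player.

\begin{lemma}\label{lem:pair}
Let \(\rho(a):=2-(2a-1)^+\). If \(a_i\in(0,1]\), \(x_i\geq0\) and \(\sum_ia_ix_i\leq1\), then
\[
\sum_{i,j}x_ix_j\,\beta(a_i,a_j)\leq\sum_ix_i\,\rho(a_i).
\]
\end{lemma}
\begin{proof}
Let \(\varphi(a):=\sqrt{(1-a)(2a-1)}\) for \(a\geq\frac12\), and \(\varphi(a):=-\frac12\sqrt{a(1-2a)}\) for \(a<\frac12\). We claim that for all \(a,b\in(0,1]\),
\begin{equation}\label{eq:pair}
D(a,b):=\rho(a)b+\rho(b)a-\beta(a,b)-\beta(b,a)\geq2\varphi(a)\varphi(b).
\end{equation}
Multiplying by \(x_ix_j/2\) and summing then gives the lemma:
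\[
\sum_{i,j}x_ix_j\beta(a_i,a_j)\leq\Big(\sum_ix_i\rho(a_i)\Big)\Big(\sum_ia_ix_i\Big)-\Big(\sum_ix_i\varphi(a_i)\Big)^2 .
\]
To prove \eqref{eq:pair}, note that \(\beta(a,b)=\beta(b,a)=1\) if \(a+b\geq1\), while
\begin{equation}\label{eq:id}
a+b-\beta(a,b)=(1-a-b)\,q(a)\qquad\text{if }a+b\leq1.
\end{equation}

\emph{Case 1: \(a,b\geq\frac12\).} Here \(D=3a+3b-4ab-2=(1-a)(2b-1)+(1-b)(2a-1)\). By the AM--GM inequality, this is at least \(2\varphi(a)\varphi(b)\).

\emph{Case 2: \(a,b<\frac12\).} By \eqref{eq:id}, \(D=(1-a-b)(q(a)+q(b))\geq(1-a-b)(a+b)\). On the other hand,
\[
2\varphi(a)\varphi(b)=\tfrac12\sqrt{ab}\,\sqrt{(1-2a)(1-2b)}\leq\tfrac14(a+b)(1-a-b).
\]

\emph{Case 3: \(a\geq\frac12>b\).} Let \(P:=(2a-1)b\) and \(Q:=(1-a)(1-2b)\). Then \(P-Q=a+b-1\) and \(2\varphi(a)\varphi(b)=-\sqrt{PQ}\). So \eqref{eq:pair} reads
\[
2(a+b)-\beta(a,b)-\beta(b,a)\geq P-\sqrt{PQ}.
\]
If \(a+b\leq1\), the left side is nonnegative by \eqref{eq:id}, and the right side is nonpositive since \(P\leq Q\). If \(a+b>1\), the left side is \(2(P-Q)\), and the right side is at most \(P-Q\) since \(P>Q\).
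\end{proof}

The next lemma concerns a single deal. Let \(\kappa:=k-1\geq2\) and \(\mu:=2/\kappa\leq1\). For \(x\in(0,1)\) and \(a\in[0,1]\), define
\[
h_x(a):=(2a-1)^++x\min\{1,q(a)\}-\mu a .
\]

\begin{lemma}\label{lem:scalar}
Let \(x\in(0,1)\) and \(a_1,\dots,a_k\in[0,1]\) satisfy \((1-x)\sum_iq(a_i)>\kappa-x\). Then
\[
\sum_{i=1}^kh_x(a_i)\geq1+x-\frac{\mu}{x}.
\]
\end{lemma}
\begin{proof}
Write \(h:=h_x\). For \(a\geq\frac12\) we have \(h(a)=x-1+(2-\mu)a\), which is increasing in \(a\).

\emph{Case 1: \(x\leq1/\kappa\).} For \(a\leq\frac12\),
\[
h(a)=\frac{x}{1-a}+\mu(1-a)-x-\mu\geq-(\sqrt\mu-\sqrt x)^2 .
\]
By monotonicity, this lower bound also holds for \(a\geq\frac12\). Let \(s:=\sqrt{x/\mu}\), so that \(s^2\leq\frac12\). Using \(k\mu\leq3\) and \(s(1-s)\leq\frac14\), we get
\[
-\sum_ih(a_i)\leq3(1-s)^2\leq\frac{3}{16s^2}\leq\frac{1-s^2-s^4}{s^2}\leq\frac{\mu}{x}-1-x .
\]

\emph{Case 2: \(x>1/\kappa\).} Let \(\bar x:=1-x\) and \(q_i:=q(a_i)\). We have \(\sum_iq_i>(\kappa-x)/\bar x>k\), so we may assume \(q_k>1\). As a function of \(q=q(a)\in[1,\infty]\), the value \(h(a)=x-1+(2-\mu)q/(1+q)\) is increasing and concave. So if \(q_i>1\) for some \(i<k\), we can move the excess \(q_i-1\) to \(q_k\). This keeps the hypothesis and does not increase \(\sum_ih(a_i)\). We may therefore assume that \(q_1,\dots,q_\kappa\leq1\). Let \(s\in[0,1]\) be their average.

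The hypothesis gives
\[
1+q_k>\frac{\kappa-1+2\bar x-\kappa s\bar x}{\bar x}\geq\frac{(\kappa-1)(1-s\bar x)}{\bar x}.
\]
Since \(1-a_k=1/(1+q_k)\) and \(1-s\bar x=(1-s)+sx\), convexity of \(t\mapsto1/t\) yields
\[
(\kappa-1)(1-a_k)\leq\bar x\Big(1-s+\frac sx\Big).
\]
As \(2-\mu=\mu(\kappa-1)\), we have \(h(a_k)=1+x-\mu-\mu(\kappa-1)(1-a_k)\). Hence
\[
h(a_k)-\Big(1+x-\frac\mu x\Big)\geq\frac{\mu\bar x}{x}-\mu\bar x\Big(1-s+\frac sx\Big)=\frac{\mu(1-s)\bar x^2}{x}=\sum_{i<k}\frac{\mu(1-q_i)\bar x^2}{\kappa x}.
\]
It remains to show that, for each \(i<k\), the \(i\)-th term of this sum plus \(h(a_i)\) is nonnegative. Put \(q:=q_i\) and \(\xi:=x/\mu=\kappa x/2>\frac12\). Then \(h(a_i)=xq-\mu q/(1+q)\), so after dividing by \(\mu\) we need
\[
\xi q-\frac{q}{1+q}+\frac{(1-q)\bar x^2}{2\xi}\geq0 .
\]
This is clear if \(\xi\geq1\). Otherwise \(\bar x=1-\mu\xi\geq1-\xi>0\). The left side multiplied by \(2\xi(1+q)\) is then at least
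\[
2\xi q(\xi+\xi q-1)+(1-q^2)(1-\xi)^2=(1-\xi-\xi q)^2+q^2(2\xi-1)\geq0 .\qedhere
\]
\end{proof}

We now combine the two lemmas.

\begin{lemma}\label{lem:cheap}
Let \(E\neq\emptyset\), and let \(x\) be an extreme point of \eqref{eq:lp} with \(\supp(x)=E\). Then some deal \(e\) has \(\cost(e)\leq2k-1\).
\end{lemma}
\begin{proof}
Suppose that every deal has cost greater than \(2k-1\). For \(v\in e\), let
\[
C_{ve}:=\sum_{f\neq e,\ f\ni v}x_f\,\beta(a_{ve},a_{vf}),\qquad\text{so that}\quad\cost(e)=x_e+\sum_{v\in e}C_{ve}.
\]
If \(a_{ve}<1\), the capacity constraint of \(v\) gives
\begin{equation}\label{eq:C}
C_{ve}\leq\frac{1-a_{ve}x_e}{1-a_{ve}}=1+(1-x_e)\,q(a_{ve}).
\end{equation}
If \(a_{ve}=x_e=1\), then no other deal involves \(v\), and \(C_{ve}=0\). Thus a deal with \(x_e=1\) would have cost at most \(k+1\leq2k-1\). It follows that \(0<x_e<1\) for all \(e\), and this has two consequences.

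First, by \eqref{eq:C}, each deal satisfies \((1-x_e)\sum_{v\in e}q(a_{ve})>\kappa-x_e\). This is trivially true also if some \(a_{ve}=1\). Pad the list of demands of \(e\) with zeros to length \(k\). Since \(h_x(0)=0\), Lemma~\ref{lem:scalar} gives
\begin{equation}\label{eq:each}
\sum_{v\in e}h_{x_e}(a_{ve})\geq1+x_e-\frac{\mu}{x_e}.
\end{equation}

Second, since \(x\) is an extreme point, at least \(|E|\) capacity constraints are tight. Hence
\begin{equation}\label{eq:count}
\sum_{e}x_e\Big(\sum_{v\in e}a_{ve}-\frac1{x_e}\Big)=\sum_v\sum_ea_{ve}x_e-|E|\geq0 .
\end{equation}

Now apply Lemma~\ref{lem:pair} to the deals of a player \(v\), and move the diagonal terms to the right side:
\[
\sum_{e\ni v}x_eC_{ve}\leq\sum_{e\ni v}x_e\Big(2-(2a_{ve}-1)^+-x_e\min\{1,q(a_{ve})\}\Big)=\sum_{e\ni v}x_e\big(2-h_{x_e}(a_{ve})-\mu a_{ve}\big).
\]
Sum this over all players, and use \(|e|\leq k\), \eqref{eq:count} and \eqref{eq:each} in turn. We obtain
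\begin{align*}
\sum_ex_e\big(\cost(e)-(2k-1)\big)&\leq\sum_ex_e\Big(1+x_e-\sum_{v\in e}h_{x_e}(a_{ve})-\mu\sum_{v\in e}a_{ve}\Big)\\
&\leq\sum_ex_e\Big(1+x_e-\sum_{v\in e}h_{x_e}(a_{ve})-\frac{\mu}{x_e}\Big)\leq0 .
\end{align*}
This is a contradiction, since the left side is positive.
\end{proof}

\begin{algorithm}[ht]
\caption{\(\textsc{Pack}(E,w)\), rounding with arbitrary demands}\label{alg:sparse}
remove from \(E\) all deals with \(w_e\leq0\)\;
\lIf{\(E=\emptyset\)}{\Return \(\emptyset\)}
compute an optimal extreme point \(x\) of \eqref{eq:lp}, and set \(E\leftarrow\supp(x)\)\;
choose \(e\in E\) with \(\cost(e)\leq2k-1\)\;
\(w'\leftarrow w-w_e\,b^e\)\;
\(M'\leftarrow\textsc{Pack}(E\setminus\{e\},w')\)\;
\lIf{\(M'+e\) is feasible}{\Return \(M'+e\)}
\Return \(M'\)\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We show by induction on \(|E|\) that, for weights of any sign, Algorithm~\ref{alg:sparse} returns a feasible set of weight at least \(\nu_f/(2k-1)\). Removing deals of nonpositive weight does not change \(\nu_f\), and the claim is trivial if no deal remains. Otherwise \(x\neq0\). The restriction of \(x\) to its support is again an extreme point, so the deal \(e\) exists by Lemma~\ref{lem:cheap}.

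Let \(M\) be the output, which is feasible by construction. Since \(w'_e=0\), the induction hypothesis gives \(w'(M)=w'(M')\geq w'^\top x/(2k-1)\). We also have \(b^e(M)\geq1\), either because \(e\in M\) or by \eqref{eq:block}. Therefore
\[
w(M)=w'(M)+w_e\,b^e(M)\geq\frac{w'^\top x+w_e\cost(e)}{2k-1}=\frac{w^\top x}{2k-1}.
\]
There are at most \(|E|\) recursive calls. Weights never increase, and nonpositive weights are discarded. Each call multiplies the common denominator of the weights by at most a common denominator of the numbers \(\beta(a_{ve},a_{vf})\). So all numbers have polynomial size, and the running time is polynomial.

For the lower bound we recall the example of~\cite{BKNS}. Take \(2k-1\) unit-weight deals and \(2k-1\) players, indexed modulo \(2k-1\), with the constraints
\[
x_i+\varepsilon(x_{i+1}+\dots+x_{i+k-1})\leq1 .
\]
Each deal involves \(k\) players. No two deals are feasible together, so \(\nu=1\). Setting every variable to \(1/(1+(k-1)\varepsilon)\) shows that \(\nu_f\to2k-1\) as \(\varepsilon\to0\).
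\end{proof}

In terms of bargaining, the theorem says that a subsidy of \(2k-2\) times the realized value always suffices, and that this constant cannot be lowered.

\section{Cooperative Matching Games}\label{sec:core}

For \(S\subseteq V\), let \(\nu(S)\) be the maximum weight of a feasible set of deals whose players all lie in \(S\). A vector \(\pi\in\R_{\geq0}^V\) is in the \emph{\(\alpha\)-core} if \(\pi(V)\leq\nu\) and \(\pi(S)\geq\alpha\,\nu(S)\) for all \(S\subseteq V\). Scaling a dual solution, as in~\cite{Vazirani,XLF}, gives the following.

\begin{corollary}
One can compute in polynomial time a feasible set \(M\) and a vector \(\pi\) in the \(\alpha\)-core with \(\pi(V)\leq w(M)\), where \(\alpha=1/2\) for group capacities and \(\alpha=1/(2k-1)\) for arbitrary demands with \(k\geq3\).
\end{corollary}
\begin{proof}
Theorems~\ref{thm:tree} and~\ref{thm:sparse} give a set \(M\) with \(w(M)\geq\alpha\nu_f\). Let \(y\) be optimal for \eqref{eq:dual}, let \(z_e:=(w_e-a_e^\top y)^+\), and set
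\[
\pi_v:=\alpha\Big(c_vy_v+\sum_{e\ni v}\frac{z_e}{|e|}\Big).
\]
Then \(\pi(V)=\alpha\nu_f\leq w(M)\). If \(N\) is a feasible set of deals within \(S\), then \(\pi(S)\geq\alpha\sum_{e\in N}(a_e^\top y+z_e)\geq\alpha\,w(N)\).
\end{proof}

The example in~\cite{GSV} shows that the core can be nonempty when no stable outcome exists. With arbitrary demands, the two notions also differ in their worst-case factors. For bargaining the factor is \(2k-1\), by Theorem~\ref{thm:sparse}, whereas the \(1/k\)-core is never empty.

To see this, let \(M\) be a maximum-weight feasible set, and put \(\pi_v:=\frac1k\sum_{e\in M,\,e\ni v}w_e\). Then \(\pi(V)\leq\nu\). Given \(S\), we can replace the deals of \(M\) that meet \(S\) by an optimal set of deals within \(S\), and the result is feasible. By optimality of \(M\), \(\nu(S)\) is at most the weight of the replaced deals, which is at most \(k\,\pi(S)\). This argument needs an optimal \(M\). We do not know whether the factor \(k\) can be achieved in polynomial time.

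\end{document}
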